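\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\rH}{\textup{rainbow-}H}
\newcommand{\rC}{\textup{rainbow-}C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}

\title{Improved Bounds for Generalized Rainbow Tur\'an Numbers of Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ex(n,C_3,\rC_t)$ be the largest number of triangles in a properly edge-colored $n$-vertex graph without a rainbow $t$-cycle. Balogh, Delcourt, Heath and Li proved that $\ex(n,C_3,\rC_{2k+1})=O_k(n^{1+1/k})$, and a matching lower bound is unknown for odd $k\geq7$. For $t\in\{2k,2k+1\}$ we prove that
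\[\Omega_k\bigl(n^{1+4/(5k+4)}\bigr)\leq\ex(n,C_3,\rC_t)\leq Ck^2n^{1+1/k},\]
where $C$ is an absolute constant. The factor $k^2$ is best possible in a bound valid for all $n$ and $k$. The lower bound comes from graphs of girth greater than $2k$ which, for every $k\geq10$, have polynomially more edges than those of Lazebnik, Ustimenko and Woldar.
\end{abstract}

\section{Introduction}

For a graph or family of graphs $H$, the \emph{Tur\'an number} $\ex(n,H)$ is the largest size of an $n$-vertex graph with no copy of $H$. Two of its variants are relevant here. Keevash, Mubayi, Sudakov and Verstra\"ete~\cite{KMSV} defined the \emph{rainbow Tur\'an number} $\ex^*(n,H)$, where the host graph is properly edge-colored and only rainbow copies of $H$ are forbidden. Alon and Shikhelman~\cite{AS} studied the \emph{generalized Tur\'an number} $\ex(n,F,H)$, where copies of $F$ are counted instead of edges.

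Making both changes gives the \emph{generalized rainbow Tur\'an number} $\ex(n,F,\rH)$ of Gerbner, M\'esz\'aros, Methuku and Palmer~\cite{GMMP}. When $F$ and $H$ are cycles, B.~Janzer~\cite{J1} found its order of magnitude unless $F$ is a triangle. For triangles he proved the following.

\begin{theorem}[Janzer~\cite{J1}]\label{thm Janzer}
Fix $k\geq2$ and $t\in\{2k,2k+1\}$. Then
\[\ex(n,C_3,\rC_t)\geq\ex(n,C_3,C_t)=\Omega(\ex(n,\{C_4,C_6,\dots,C_{2k}\})).\]
If $t\equiv1,2\pmod4$, then $\ex(n,C_3,\rC_t)=\Omega(n^{1+1/k})$. If $t=2k$, then $\ex(n,C_3,\rC_t)=O(\ex^*(n,C_{2k}))$.
\end{theorem}

O.~Janzer~\cite{J2} showed that $\ex^*(n,C_{2k})=O_k(n^{1+1/k})$, which gives an upper bound for even $t$. Odd $t$ was treated soon afterwards.

\begin{theorem}[Balogh, Delcourt, Heath and Li~\cite{BDHL}]\label{thm BDHL}
For each fixed $k\geq2$, $\ex(n,C_3,\rC_{2k+1})=O(n^{1+1/k})$.
\end{theorem}

Their proof bounds the number of triangles by $O(k)\cdot\ex^*(n,C_{2k})$. Kim, Lee, Liu and Tran~\cite{KLLT} lowered the constant in O.~Janzer's theorem from $2^{O(k^2)}$ to $O(k^3)$, so Theorem~\ref{thm BDHL} holds with constant $O(k^4)$. (The value $O(k^2)$ in the abstract of their preprint would give $O(k^3)$.) Our first result reduces this to $O(k^2)$ and covers all cliques.

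\begin{theorem}\label{thm upper}
There is an absolute constant $C$ such that for all $n$, all $k\geq2$ and $t\in\{2k,2k+1\}$,
\[\ex(n,C_3,\rC_t)\leq Ck^2n^{1+1/k}.\]
More generally, $\ex(n,K_r,\rC_t)\leq C(3t)^{r-3}k^2n^{1+1/k}$ for every $r\geq3$.
\end{theorem}

Together with disjoint copies of $K_{t-1}$, this gives
\[\ex(n,K_r,\rC_t)=\Theta_r(t^{r-1}n)\qquad\text{whenever }k\geq\log_2n\text{ and }r<t\leq n.\]
So the power of $k$ cannot be lowered in a bound for all $n$ and $k$. We do not claim that it is optimal when $k$ is fixed and $n\to\infty$. To obtain Theorem~\ref{thm upper} from the reduction in~\cite{BDHL}, one would need $\ex^*(n,C_{2k})=O(kn^{1+1/k})$. That would imply the conjecture that $O(n\log n)$ edges force a rainbow cycle, for which the best bound is $O(n\log n\log\log n)$~\cite{ABSZZ}.

We turn to lower bounds for fixed $k$. The order of magnitude is open when $t\equiv0,3\pmod4$ and $k\notin\{2,3,5\}$. In these cases Theorem~\ref{thm Janzer} and the graphs of Lazebnik, Ustimenko and Woldar~\cite{LUW} give
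\begin{equation}\label{eqn LUW}
\ex(n,C_3,\rC_t)=\Omega\bigl(n^{1+2/(3k-3+\epsilon)}\bigr),
\end{equation}
where $\epsilon=0$ for odd $k$ and $\epsilon=1$ for even $k$. We improve the exponent for every $k\geq10$.

\begin{theorem}\label{thm girth}
For each fixed $k\geq2$ there are bipartite $n$-vertex graphs of girth greater than $2k$ with $\Omega(n^{1+4/(5k+4)})$ edges. Consequently, for $t\in\{2k,2k+1\}$,
\[\ex(n,C_3,\rC_t)\geq\ex(n,C_3,C_t)=\Omega\bigl(n^{1+4/(5k+4)}\bigr).\]
\end{theorem}

For large $k$ these graphs have girth about $\frac85\log_dn$, where $d$ is the degree. The ratio $8/5$ is not new. Kadria and Roditty~\cite[Lemma~5]{KR} quote a 2026 construction, labeled [Dou26] there, of $d$-regular graphs of girth at least $\frac85\log_{d-1}n-C(d)$. That statement prompted Theorem~\ref{thm girth}. We have not seen its proof, which may well use the same groups. As quoted it concerns fixed $d$, whereas for fixed $k$ the degree must grow as a power of $n$.

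A separate construction, which does use the colors, is better than both \eqref{eqn LUW} and Theorem~\ref{thm girth} for $t\in\{16,20,28\}$.

\begin{theorem}\label{thm cube roots}
If $t\geq4$ is fixed and $3\nmid t$, then $\ex(n,C_3,\rC_t)=\Omega\bigl(n^{1+1/\lceil2(t-1)/3\rceil}\bigr)$.
\end{theorem}

Thus \eqref{eqn LUW} is improved in every open case except $t\in\{8,12,15,19\}$. We do not settle the conjecture that the exponent in Theorem~\ref{thm BDHL} is sharp for odd $k$.

In Section~\ref{sec upper} we prove Theorem~\ref{thm upper} by finding a slightly shorter cycle with few repeated colors, and then using triangles to remove the repetitions and correct the length. Theorems~\ref{thm girth} and~\ref{thm cube roots} are proved in Sections~\ref{sec girth} and~\ref{sec cube roots}. The three sections are independent.

\section{No rainbow $C_t$}\label{sec upper}

Let $k\geq2$ and $t\in\{2k,2k+1\}$. In this section a \emph{weighted graph} is a properly edge-colored bipartite graph in which each edge $e$ has a weight $s(e)\in\{1,2,4,\dots\}$ with $s(e)\leq k$. The weight will measure how many triangles are available on $e$. For $m\geq0$, call a cycle of length $t-m$ \emph{extendable} if it has distinct edges $e_1,\dots,e_m$, with $s(e_i)\geq i$ for all $i$, such that its remaining edges have distinct colors. In particular, every rainbow $2k$-cycle is extendable.

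We first show that small balls are sparse when there is no extendable cycle. The case of radius two follows an argument from~\cite{GMMP}, and the other case uses breadth-first layers as in Bondy and Simonovits~\cite{BS}.

\begin{lemma}\label{lem balls}
Let $F$ be a weighted graph with no extendable cycle. Suppose that $\rho=2$, or that $\rho$ is a positive integer and all weights are at least $4\rho+1$. Then the subgraph induced by any ball of radius $\rho$ has an orientation with all outdegrees at most $12k$.
\end{lemma}

\begin{proof}
Let $v$ be the center and let $L_i$ be the set of vertices at distance $i$ from $v$. Each $L_i$ is independent. It suffices to show that for $0\leq i<\rho$, the graph $F[L_i\cup L_{i+1}]$ has no subgraph $F'$ of minimum degree at least $6k$. Indeed, each of these graphs can then be oriented with outdegrees less than $6k$, and every vertex lies in at most two of them. The case $i=0$ is clear, so suppose that $F'$ exists for some $i\geq1$. A rainbow path with fewer than $2k$ edges which ends in $F'$ can always be prolonged by an edge of $F'$, since fewer than $4k$ neighbors of its end are forbidden.

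If $\rho=2$, then $i=1$. Greedily build a rainbow path $vx_1y_1\dots x_{k-1}y_{k-1}$ with all edges but the first in $F'$. Choose a new neighbor $x_k$ of $y_{k-1}$ in $F'$ such that neither $y_{k-1}x_k$ nor $x_kv$ has a color already used. This excludes at most $(k-1)+2(2k-2)<6k$ vertices. We obtain a rainbow $2k$-cycle, a contradiction.

In the other case $4\rho+1\leq k$. Take a rainbow path of length $2k-4\rho$ in $F'$ with both ends in $L_i$. Join its ends in a breadth-first search tree rooted at $v$. The joining path has length $2a$ with $1\leq a\leq i$, and its interior lies in earlier layers. We get a cycle of length $t-m$, where $m\in\{4\rho-2a,4\rho-2a+1\}$. Since $2a\leq m\leq4\rho+1\leq 2k-4\rho$, we can choose $m$ edges of this cycle that include all $2a$ tree edges. They all have weight at least $m$, so the cycle is extendable, a contradiction.
\end{proof}

The next lemma is the main step. We count closed walks as in~\cite{J2,KLLT}, normalizing by degrees as Janzer and Sudakov do~\cite{JS}. The additional ingredients are a cost for repeated colors that depends on the weights, and an induction on the largest weight.

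\begin{lemma}\label{lem weight}
If a weighted graph $F$ on at most $n$ vertices has no extendable cycle, then $\sum_es(e)\leq72000\,k^2n^{1+1/k}$.
\end{lemma}

\begin{proof}
Call an edge \emph{light} if its weight is at most $5\sqrt k$, and \emph{heavy} otherwise. Consider the edges of one of the two kinds, and write their total weight as $Wn$. It suffices to prove that $W\leq36000\,k^2n^{1/k}$, and we may assume that $W>0$. Repeatedly deleting vertices of weighted degree less than $W$ leaves a nonempty graph $H$, with edges of this kind only, in which every weighted degree $d(v)$ is at least $W$.

Let $S$ be the largest weight in $H$, and put $K=1200$ and $\theta=48S/(Kk)=S/(25k)$. Let $\rho=2$ in the light case and $\rho=\lfloor\sqrt k\rfloor$ in the heavy case. Then Lemma~\ref{lem balls} applies to $H$, and
\begin{equation}\label{eqn theta}
\theta\leq1/25\qquad\text{and}\qquad S\theta^{\rho-1}\leq1.
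\end{equation}
In the light case the second inequality says that $S^2\leq25k$. In the heavy case $k>25$, and so $S\leq k<(\rho+1)^2\leq25^{\rho-1}$.

For $\sigma\in\{1,2,4,\dots,S\}$ let $s_\sigma=\min(s,\sigma)$. Let $B=B_\sigma$ be the symmetric matrix indexed by $V(H)$ with
\[B_{uv}=\sqrt{\frac W{Kk^2}}\cdot\frac{s_\sigma(uv)}{\sqrt{d(u)d(v)}}\]
for $uv\in E(H)$, and with all other entries zero. The \emph{mass} of a walk is the product of the entries of $B$ along it. The closed walks of length $2j$ have total mass $h_\sigma(j)=\tr B^{2j}$. Put $g_\sigma(j)=\max(n,h_\sigma(j))$. The sequence $h_\sigma$ is convex and $h_\sigma(0)\leq n$, so $g_\sigma$ is nondecreasing. We now make two estimates for closed walks of length $2j$, where $2\leq j\leq k$.

\medskip\noindent\emph{Repeated vertices.}
Orient the ball of radius $\rho$ around a vertex $v$ as in Lemma~\ref{lem balls}. For a real vector $x$ on this ball, the Cauchy--Schwarz inequality gives
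\[\sum_{u\to w}\frac{s(uw)|x_ux_w|}{\sqrt{d(u)d(w)}}
\leq\Bigl(\sum_{u\to w}\frac{s(uw)x_u^2}{d(u)}\Bigr)^{1/2}\Bigl(\sum_{u\to w}\frac{s(uw)x_w^2}{d(w)}\Bigr)^{1/2}
\leq\sqrt{\frac{12kS}W}\,\|x\|^2.\]
Hence the principal submatrix of $B$ on the ball has operator norm at most $\sqrt\theta$. Also $(B^2)_{vv}\leq S/(Kk^2)$. Now $(B^{2a})_{vv}$ is the squared norm of column $v$ of $B^a$, and walks of length $a\leq\rho$ from $v$ stay in the ball. Therefore
\[(B^{2a})_{vv}\leq\beta_a:=\frac{S\theta^{a-1}}{Kk^2}\qquad(1\leq a\leq\rho).\]
Since $H$ is bipartite, a closed walk with a repeated vertex splits there into two closed walks of even length. The total mass of such walks is thus at most
\[2j\sum_{1\leq a\leq j/2}\ \sum_v(B^{2a})_{vv}(B^{2j-2a})_{vv}.\]
The sequence $a\mapsto(B^{2a})_{vv}$ is log-convex, so each term with $a>\rho$ is at most the term with $a=\rho$. By \eqref{eqn theta}, this mass is at most
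\begin{equation}\label{eqn vertices}
2k\Bigl(\sum_{a=1}^\rho\beta_a+k\beta_\rho\Bigr)g_\sigma(j-1)\leq2k\Bigl(\frac2{Kk}+\frac1{Kk}\Bigr)g_\sigma(j-1)=\frac6K\,g_\sigma(j-1).
\end{equation}

\medskip\noindent\emph{Repeated colors.}
Define the \emph{cost} of a closed walk as the sum of $(s_\sigma(e)s_\sigma(e'))^{-1/2}$ over all unordered pairs of steps $e,e'$ of the same color. For a color $\alpha$, let $M_\alpha$ have entries $B_{uv}/\sqrt{s_\sigma(uv)}$ on the edges of color $\alpha$, and zero elsewhere. When we sum mass times cost over all closed walks, each pair of positions contributes $\sum_\alpha\tr(M_\alpha B^aM_\alpha B^b)$ for some $a,b\geq0$ with $a+b=2j-2$. Write $M_\alpha=(\mu_{xy})$ in an orthonormal eigenbasis of $B$, with eigenvalues $\lambda_x$. The weighted AM--GM inequality and the symmetry of $M_\alpha$ give
\[\tr(M_\alpha B^aM_\alpha B^b)=\sum_{x,y}\mu_{xy}^2\lambda_y^a\lambda_x^b\leq\sum_{x,y}\mu_{xy}^2\lambda_x^{2j-2}=\tr(M_\alpha^2B^{2j-2}).\]
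Each color class is a matching, so in the original basis $\sum_\alpha M_\alpha^2$ is diagonal. Its entry at $v$ is $\sum_{u\in N_H(v)}B_{uv}^2/s_\sigma(uv)\leq1/(Kk^2)$. There are at most $2k^2$ pairs of positions, so
\begin{equation}\label{eqn colors}
\sum_{\text{closed $2j$-walks}}\text{mass}\cdot\text{cost}\leq\frac2K\,g_\sigma(j-1).
\end{equation}

\medskip\noindent\emph{A recurrence.}
Let $i\geq0$ satisfy $2i+1\leq\sigma$. Put $j=k-i$ and $m=t-2j\in\{2i,2i+1\}$. Note that $j\geq2$, because $\sigma\leq k$. We claim that a $2j$-cycle is extendable if its cost is less than $(2i+1)/\sigma$ and it has at least $m$ edges of weight at least $\sigma$.

From each pair of its edges with the same color, select one with the larger value of $s_\sigma$. Let $R$ be the set of selected edges. The edges outside $R$ have distinct colors, and
\[\sum_{e\in R}\frac1{s_\sigma(e)}<\frac{2i+1}\sigma\leq1.\]
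It follows that $|R|\leq2i\leq m$. It also follows that if $R$ is listed as $e_1,e_2,\dots$ in nondecreasing order of $s_\sigma$, then $s_\sigma(e_l)\geq l$ for each $l$. Appending $m-|R|$ further edges of weight at least $\sigma\geq m$ proves the claim.

So every closed $2j$-walk has a repeated vertex, or has cost at least $(2i+1)/\sigma$, or is a cycle with at most $2i$ edges of weight at least $\sigma$. The last case cannot occur when $\sigma=1$. When $\sigma\geq2$, replacing $B_\sigma$ by $B_{\sigma/2}$ divides the mass of such a cycle by at most $2^{2i}\leq2^{\sigma-1}$. Set $g_{1/2}(k)=n$ and $Z=2^\sigma g_{\sigma/2}(k)\geq n$. Then \eqref{eqn vertices} and \eqref{eqn colors} yield
\begin{equation}\label{eqn recurrence}
h_\sigma(k-i)\leq\frac8K\cdot\frac\sigma{2i+1}\,g_\sigma(k-i-1)+\frac Z2.
\end{equation}

Let $i_0$ be the largest allowed value of $i$. Since $\sigma/(2i_0+1)\leq2$, we get $h_\sigma(k-i_0)\leq\frac12g_\sigma(k-i_0)+\frac12Z$, and hence $g_\sigma(k-i_0)\leq Z$. Applying \eqref{eqn recurrence} for $i=i_0-1,\dots,0$ in turn gives
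\[g_\sigma(k)\leq Z\prod_{i=0}^{i_0-1}\frac\sigma{2i+1}\leq Z\,\frac{\sigma^{i_0}}{i_0!}\leq(2\mathrm e)^\sigma g_{\sigma/2}(k).\]
As $1+2+4+\dots+S<2k$, we conclude that $h_S(k)\leq(2\mathrm e)^{2k}n$. On the other hand, $(\sqrt{d(v)})_v$ is an eigenvector of $B_S$ with eigenvalue $\sqrt{W/(Kk^2)}$, so $h_S(k)\geq(W/(Kk^2))^k$. Thus $W\leq4\mathrm e^2Kk^2n^{1/k}\leq36000\,k^2n^{1/k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm upper}]
Suppose that $G$ is properly edge-colored, has $n$ vertices, and has no rainbow $C_t$. Let $\tau(e)$ be the smaller of $3t$ and the number of triangles containing $e$.

Every subgraph of $G$ with at least one edge has an edge lying in fewer than $3t$ of its triangles. Otherwise we could start from a triangle, which is rainbow, and repeatedly replace an edge by the other two sides of a triangle. Fewer than $3t$ choices would repeat a vertex or a color at any stage, so we would reach a rainbow $C_t$. Now delete the edges of $G$ one at a time, always choosing one that lies in fewer than $3t$ remaining triangles. Deleting $e$ destroys at most $\tau(e)^{r-2}\leq(3t)^{r-3}\tau(e)$ copies of $K_r$. It therefore suffices to show that $\sum_e\tau(e)\leq Ck^2n^{1+1/k}$.

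As in~\cite{BDHL}, we split both the vertices and the colors at random. Fix $\tau(e)$ triangles on each edge $e$. Independently and uniformly, place each vertex in one of $V_1,V_2,V_3$ and each color in one of $X,Y$. Call a triangle $uvw$ fixed for $uv$ \emph{good} if $uv$ joins $V_1$ to $V_2$ and has its color in $X$, while $w\in V_3$ and the colors of $uw$ and $vw$ are in $Y$. This has probability $\frac29\cdot\frac12\cdot\frac13\cdot\frac14=\frac1{108}$. Writing $\gamma(e)$ for the number of good triangles on $e$, we may fix an outcome with $\sum_e\gamma(e)\geq\frac1{108}\sum_e\tau(e)$.

Let $F$ consist of the edges with $\gamma(e)>0$, and let $s(e)$ be the largest power of two not exceeding $\min(\lceil\gamma(e)/5\rceil,k)$. Since $\gamma(e)\leq3t\leq15k/2$, we have $s(e)\geq\gamma(e)/15$.

Suppose that $F$ has an extendable cycle, with special edges $e_1,\dots,e_m$. Replace these in order, each by the other two sides of one of its good triangles. Each earlier replacement uses one vertex of $V_3$ and two colors of $Y$, so it rules out at most five good triangles on $e_i$. Since $s(e_i)\geq i$, we have $\gamma(e_i)>5(i-1)$, so a choice remains. The result is a rainbow $C_t$ in $G$, a contradiction. Lemma~\ref{lem weight} now gives $\sum_e\tau(e)\leq108\cdot15\cdot72000\,k^2n^{1+1/k}$.
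\end{proof}

\section{No cycles of length at most $2k$}\label{sec girth}

Like the graphs of Lubotzky, Phillips and Sarnak~\cite{LPS} and Margulis~\cite{M}, ours are quotients of a tree by a congruence subgroup. Instead of quaternions we use a unitary group in a division algebra of degree four. Unitary groups in division algebras of degree three were used to construct Ramanujan bigraphs in~\cite{BFGKMW}. Throughout this section $k$ is fixed, and implied constants do not depend on the prime $p$.

We begin with the algebra; see~\cite{R} for the standard facts on cyclic algebras and orders. The field $K=\QQ(\cos(\pi/8))$ is totally real and cyclic of degree four, with Galois group $(\ZZ/16\ZZ)^\times/\{\pm1\}$. Let $\sigma$ be a generator, extended to $K(i)$ by $\sigma(i)=i$. For $x\in K(i)$ put
\[D(x)=\diag(x,\sigma x,\sigma^2x,\sigma^3x),\qquad
z=\begin{pmatrix}0&1&0&0\\0&0&1&0\\0&0&0&1\\a&0&0&0\end{pmatrix},\qquad a=\frac{2+i}{2-i}.\]
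The matrices $\sum_{j=0}^3D(x_j)z^j$ form a cyclic algebra $\Delta\subset M_4(\CC)$ with center $\QQ(i)$, and its reduced norm is the determinant. The prime $5$ is inert in $K$. Hence at the prime $2+i$ the extension $K(i)/\QQ(i)$ is unramified of local degree four, and $a$ is a uniformizer. The local invariant there has order four, so $\Delta$ is a division algebra. That is,
\begin{equation}\label{eqn division}
\det x\neq0\qquad\text{for every nonzero }x\in\Delta.
\end{equation}

Write $x^*$ for the conjugate transpose. Since $D(x)^*=D(\bar x)$ and $z^*=z^{-1}$, the algebra $\Delta$ is closed under $*$. Fix a $\ZZ[i]$-order $\cO\subset\Delta$ with $\cO^*=\cO$, for example the intersection of any such order with its image under $*$. Then $\cO$ is a lattice of full rank $32$ in $M_4(\CC)$, and its elements have characteristic polynomials over $\ZZ[i]$. The set $\cH=\{y\in\cO:y^*=y\}$ is a lattice of rank $16$. For every sufficiently large prime $\ell$ there is an isomorphism
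\begin{equation}\label{eqn local}
\cO\otimes\ZZ_\ell\cong M_4(\ZZ[i]\otimes\ZZ_\ell)
\end{equation}
which preserves determinants and takes $*$ to the conjugate transpose. Indeed, almost all completions of an order are matrix rings. On such a ring $*$ is the adjoint for a unimodular Hermitian form, and for odd $\ell$ this form has an orthonormal basis.

Let $p\equiv-1\pmod{16}$ be a large prime. It splits completely in $K$, so $K$ has an ideal of norm $p$. Multiplying by one of finitely many representatives of the narrow ideal classes gives an ideal with a totally positive generator $\beta$. Taking a fixed positive integer multiple of $D(\beta)$, we obtain a positive definite matrix $b\in\cH$ such that $(\det b)/p$ is a bounded positive integer. Define the group
\[\Gamma=\{\gamma\in\cO[1/p]:\gamma^*b\gamma=b,\ \det\gamma=1\}.\]

Next we describe the tree. Since $p\equiv3\pmod4$, the field $E=\QQ_p(i)$ is the unramified quadratic extension of $\QQ_p$. Let $R$ be its ring of integers. Through \eqref{eqn local}, the matrix $b$ defines a Hermitian form on $E^4$. Its determinant has valuation one, so the form has Witt index one. For an $R$-lattice $\Lambda\subset E^4$, let $\Lambda^\vee$ be the dual lattice. Let $T$ be the graph whose vertices are the lattices with $p\Lambda^\vee\subseteq\Lambda\subseteq\Lambda^\vee$, two being adjacent when one properly contains the other. This is the standard lattice model of the Bruhat--Tits building of the special unitary group of the form. As the Witt index is one, $T$ is a tree; see~\cite{AN,T}.

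The \emph{type} of a vertex $\Lambda=gR^4$ is $\dim_{\FF_{p^2}}\Lambda^\vee/\Lambda=1+2v_p(\det g)$, so it is $1$ or $3$. Each edge consists of a lattice of type $1$ and a sublattice of type $3$, and their quotient is an $R$-module of length one. The neighbors of $\Lambda$ correspond to the isotropic lines of a nondegenerate three-dimensional Hermitian space over $\FF_{p^2}$. This space is $\Lambda/p\Lambda^\vee$ for type $1$ and $\Lambda^\vee/\Lambda$ for type $3$. Thus $T$ is $(p^3+1)$-regular. The group $\Gamma$ acts on $T$ and preserves types.

Choose a prime $m$ with $2p^{k/4}<m\leq4p^{k/4}$. For large $p$, the isomorphism \eqref{eqn local} holds at $m$, and $m\nmid\det b$. Let $\Gamma(m)$ be the kernel of reduction modulo $m$. The quotient $\Gamma/\Gamma(m)$ embeds in $\mathrm{SL}_4(\FF_m)$ or $\mathrm{SU}_4(\FF_m)$, so
\begin{equation}\label{eqn index}
[\Gamma:\Gamma(m)]\leq m^{15}=O(p^{15k/4}).
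\end{equation}

\begin{lemma}\label{lem displacement}
Every $\gamma\in\Gamma(m)$ with $\gamma\neq1$ moves every vertex of $T$ a distance greater than $2k$.
\end{lemma}

\begin{proof}
Suppose that the path from $\Lambda$ to $\gamma\Lambda$ has length at most $2k$. At most $k$ of its steps pass to a larger lattice. So if $\Lambda'$ is the sum of all lattices on the path, then $\Lambda'/\Lambda$ has length at most $k$. Since $(\gamma-1)\Lambda\subseteq\Lambda'$, it follows that $v_p(\det(\gamma-1))\geq-k$. Also $\gamma-1\in m\cO[1/p]$. Therefore $p^k\det(\gamma-1)\in m^4\ZZ[i]$, and this number is nonzero by \eqref{eqn division}.

As a complex matrix, $\gamma$ preserves a positive definite form, so its eigenvalues have absolute value one. Hence $|\det(\gamma-1)|\leq16$. We obtain $m^4\leq16p^k$, contrary to the choice of $m$.
\end{proof}

The group $\Gamma$ varies with $p$, so we also need to bound its number of orbits in terms of $p$. Write $\|\cdot\|$ for the operator norm. For a sufficiently large integer constant $A$, put
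\[X_p=\bigl\{y\in\cH:\|y\|\leq Ap^{1/4},\ \det y\in\{p,2p,\dots,Ap\}\bigr\}.\]

\begin{lemma}\label{lem orbits}
The group $\Gamma$ has $O(|X_p|)$ orbits on the vertices of type $1$.
\end{lemma}

\begin{proof}
Let $\Lambda=gR^4$ have type $1$, so that $\det g$ is a unit of $R$. Then $L=\cO[1/p]\cap gM_4(R)$ is a lattice in $M_4(\CC)$ with the same covolume as $\cO$. Left multiplication by $b^{1/2}$ multiplies volumes by $(\det b)^4=O(p^4)$. By Minkowski's theorem in dimension $32$, there is a nonzero $x\in L$ with $\|b^{1/2}x\|=O(p^{1/8})$.

Put $y=x^*bx$, so that $\|y\|=O(p^{1/4})$. Viewed in $M_4(E)$, the entries of $y$ are inner products of vectors of $\Lambda$, and so they lie in $R$. Hence $y\in\cH$. Similarly $\delta=\det x$ lies in $\ZZ[i]$, and $\delta\neq0$ by \eqref{eqn division}. From $|\delta|^2\det b=\det y=O(p)$ we see that $\delta$ is bounded and that $y\in X_p$. As $p$ is large, $\delta$ is a unit of $R$, and therefore $\Lambda=xR^4$.

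Assign to $\Lambda$ the triple consisting of $y$, $\delta$, and the residue of $x$ modulo $\delta\cO[1/p]$. There are $O(|X_p|)$ possible triples. Suppose that $x_1R^4$ and $x_2R^4$ receive the same triple. By the Cayley--Hamilton theorem, $\delta x_1^{-1}\in\cO[1/p]$. Thus
\[\gamma=x_2x_1^{-1}=1+(x_2-x_1)x_1^{-1}\in\cO[1/p].\]
Moreover, $\det\gamma=1$ and $\gamma^*b\gamma=b$. So $\gamma\in\Gamma$, and the two vertices lie in the same orbit.
\end{proof}

To bound $|X_p|$ we average over $p$, using the large sieve in the following form~\cite[Chapter~12]{S}. Suppose that $X\subset\ZZ^d$ lies in a cube of side $N\geq Q^2$, and that for each prime $\ell\leq Q$ it avoids a proportion at least $\omega_\ell<1$ of the classes in $(\ZZ/\ell\ZZ)^d$. Then
\[|X|=O_d(N^d/\Sigma),\qquad\text{where}\qquad\Sigma=\sum_{\substack{q\leq Q\\q\text{ squarefree}}}\ \prod_{\ell\mid q}\frac{\omega_\ell}{1-\omega_\ell}.\]

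\begin{lemma}\label{lem average}
For every large $P$ there is a prime $p\equiv-1\pmod{16}$ in $[P,2P]$ with $|X_p|=O(P^3)$.
\end{lemma}

\begin{proof}
There are $\Omega(P/\log P)$ primes $p\equiv-1\pmod{16}$ in $[P,2P]$, and their sets $X_p$ are disjoint. It suffices to show that the union $X$ of these sets has size $O(P^4/\log P)$. In a fixed basis of $\cH\cong\ZZ^{16}$, the set $X$ lies in a cube of side $O(P^{1/4})$. Take $Q=P^{1/8}$.

Let $\ell\leq Q$ be a prime larger than a suitable constant. No element of $X$ has determinant divisible by $\ell$. By \eqref{eqn local}, $\cH/\ell\cH$ is the space of Hermitian $4\times4$ matrices over $\ZZ[i]/\ell\ZZ[i]$. The determinant is an affine function of the top left entry, whose coefficient is a nonzero cubic polynomial in the other coordinates. This cubic vanishes on a proportion at most $3/\ell$ of the points. So we may take $\omega_\ell=(1-3/\ell)/\ell$, and we put $\omega_\ell=0$ for the finitely many small primes.

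Select each prime $\ell\leq Q^{1/4}$ independently with probability $\omega_\ell$, and let $q$ be the product of the selected primes. By Mertens' estimates, the expectation of $\log q$ is at most $\frac12\log Q$. Hence $q\leq Q$ with probability at least $1/2$, which gives
\[\Sigma\geq\frac12\prod_{\ell\leq Q^{1/4}}(1-\omega_\ell)^{-1}=\Omega(\log P).\]
The large sieve now gives the required bound on $|X|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm girth}]
Take $p$ from Lemma~\ref{lem average}, and let $G$ be the quotient of $T$ by $\Gamma(m)$. By Lemma~\ref{lem displacement}, $G$ is a simple $(p^3+1)$-regular graph of girth greater than $2k$. The types give a bipartition. By Lemma~\ref{lem orbits} and \eqref{eqn index}, one side has $O(P^{3+15k/4})$ vertices, and by regularity so does the other.

Given large $n$, let $P=cn^{4/(15k+12)}$, where $c=c(k)>0$ is small enough that $G$ has at most $n$ vertices. Disjoint copies of $G$ cover at least half of an $n$-vertex set, and they have $\Omega(nP^3)=\Omega(n^{1+4/(5k+4)})$ edges in total. The bound for triangles follows from Theorem~\ref{thm Janzer}.
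\end{proof}

\section{No rainbow $C_t$ when $3\nmid t$}\label{sec cube roots}

The last construction uses power sums and Newton's identities, as in the classical constructions of $B_k$-sets and BCH codes. Leaving out the exponents divisible by three both creates the triangles and reduces the dimension. A similar saving appears in the quaternary codes of Roth and Zeh~\cite{RZ}.

\begin{proof}[Proof of Theorem~\ref{thm cube roots}]
Let $J=\{1\leq j\leq t-1:3\nmid j\}$ and $d=|J|=\lceil2(t-1)/3\rceil$. For large $n$, choose a prime $p\equiv1\pmod3$ with $p>t$, $3p^d\leq n$ and $p=\Omega(n^{1/d})$. Let $\omega\in\FF_p^\times$ have order three, and let $A$ be a set of coset representatives for $\{1,\omega,\omega^2\}$ in $\FF_p^\times$. Put $\phi(b)=(b^j)_{j\in J}$.

On the vertex set $(\ZZ/3\ZZ)\times\FF_p^J$, join $(i,x)$ to $(i+1,x+\phi(b))$ by an edge of color $b$, for every $b\in\omega^iA$. The vertex $(i,x)$ meets each color of $\omega^iA\cup\omega^{i-1}A$ exactly once, so the coloring is proper. Since $\phi(a)+\phi(\omega a)+\phi(\omega^2a)=0$, there are at least $p^d|A|=\Omega(n^{1+1/d})$ triangles.

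Suppose that there is a rainbow $t$-cycle, and traverse it in one direction. Let $P$ and $Q$ be the sets of colors of the steps that change the first coordinate by $+1$ and $-1$, respectively. These sets are disjoint, and $|P|+|Q|=t$. Since the cycle closes up,
\[|P|\equiv|Q|\pmod3\qquad\text{and}\qquad\sum_{b\in P}b^j=\sum_{b\in Q}b^j\quad(j\in J).\]
Consider the multisets $U=P\uplus\omega Q$ and $V=\omega P\uplus Q$, each of size $t$. For $1\leq j\leq t-1$,
\[\sum_{u\in U}u^j-\sum_{v\in V}v^j=(1-\omega^j)\Bigl(\sum_{b\in P}b^j-\sum_{b\in Q}b^j\Bigr)=0.\]
By Newton's identities, the first $t-1$ elementary symmetric functions of $U$ and $V$ agree. Their products also agree, since $\omega^{|P|}=\omega^{|Q|}$. Hence $U=V$. This says that the function $1_P-1_Q$ is invariant under multiplication by $\omega$. Its support $P\cup Q$ is then a union of cosets of size three, so $3\mid t$, a contradiction.
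\end{proof}

\end{document}
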